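# Boundedness of semistable sheaves up to the boundary of the nef cone, and finiteness of heterotic bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X be a smooth projective variety of any dimension and Π a rational polyhedral subcone of its nef cone. We prove that the sheaves with given Chern classes that are semistable for some polarization in Π form a bounded family, and that Π has only finitely many stability chambers. Hence a Fano manifold carries only finitely many moduli spaces of torsion-free sheaves of each numerical type. On a Calabi–Yau threefold whose nef cone is rational polyhedral, or which satisfies the cone conjecture, the bundles allowed in heterotic string theory form finitely many families up to automorphisms. We also answer, with an explicit bound, a question of Friedman, Morgan and Witten.

## 1. Introduction

Let X be a smooth projective variety of dimension n ≥ 2 over an algebraically closed field. For a torsion-free sheaf E of rank r, put Δ(E) = 2rc₂ − (r−1)c₁². Call a subsheaf F *proper* if 0 < rk F < r, and put
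$$\xi_F=r\,c_1(F)-\operatorname{rk}(F)\,c_1(E).$$
Stability means slope stability unless stated otherwise. Polarizations are real ample classes.

Friedman, Morgan and Witten [FMW] construct bundles on an elliptic fibration π: X → B. These are stable for polarizations A + λπ\*H with λ ≫ 0, whose rays approach the boundary of the ample cone. They ask whether λ can be bounded in terms of the Chern classes, and prove this when X is a surface.

Behind this lies a basic finiteness problem. *Do the bundles with given rank, c₁ and c₂ that are stable for some polarization form finitely many families?* In the heterotic compactifications that motivated [FMW], anomaly cancellation bounds c₂, the Kähler class is a free parameter, and c₃/2 is the number of generations. See Douglas–Reinbacher–Yau [DRY] and Acharya–Douglas [AD].

### Previous results

* For one polarization, boundedness is due to Maruyama [Ma] and, in all characteristics, to Langer [La1].
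* On surfaces, the Hodge index theorem gives finitely many walls in a rational polyhedral cone; see for example [LL].
* For n ≥ 3, the general boundedness and chamber theorems concern **compact** sets of polarizations. They are due to Schmitt [Sc], Greb–Toma [GT], Greb–Ross–Toma [GRT], Mégy–Pavel–Toma [MPT] and Pavel–Ross–Toma [PRT].
* Bounds for λ are known for K3 fibrations over a curve [Th, AHS].
* Constantin–Lukas–Mishra [CLM] prove heterotic finiteness for sums of line bundles after removing a neighbourhood of the boundary of the Kähler cone. For the whole cone they give computer evidence, notably on the tetraquadric, and leave the general proof open.

### New results

Write D_I for a monomial of degree |I| in divisor classes D₁, …, D_m.

**Theorem 1.** Let D₁, …, D_m be nef integral classes spanning N¹(X)_ℝ, and let A = ΣD_i, which is ample. Given r and C, there is a constant M with the following property. Let E be torsion-free of rank r, with Δ(E)·D_I ≤ C whenever |I| = n−2. Suppose E is semistable for some H = Στ_iD_i with all τ_i > 0. Then:

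(a) |Δ(E)·D_I| ≤ M whenever |I| = n−2.

(b) μ_{A,max}(E) − μ_A(E) ≤ M.

(c) Every proper F ⊂ E with ξ_F·Hⁿ⁻¹ = 0 satisfies |ξ_F·D_I| ≤ M whenever |I| = n−1.

In characteristic zero, M depends only on r, C and the intersection numbers of the D_i.

**Theorem 2.** Let Π ⊂ Nef(X) be a rational polyhedral cone. Fix r and numerical classes c₁, c₂.

(a) The reflexive sheaves with these invariants that are semistable for some ample H ∈ Π form a bounded family. So do the torsion-free ones with a fixed Chern character.

(b) Π ∩ Amp(X) is a finite union of connected semialgebraic sets, on each of which stability and semistability of torsion-free sheaves with these invariants are independent of H. The same holds for Gieseker stability and semistability with a fixed Chern character.

If X is Fano, toric or a Mori dream space, one can take Π = Nef(X). Then only finitely many moduli spaces of a given numerical type occur over the entire ample cone.

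A *Calabi–Yau threefold* is a smooth complex projective threefold with trivial K_X and h¹(𝒪_X) = 0. Its Kähler cone is its ample cone. Fix a reductive group G ⊂ SL_r(ℂ) and κ > 0. Call a principal G-bundle *heterotic* if its associated rank r bundle V is semistable for some Kähler class, and κc₂(X) − c₂(V) lies in the closed cone of curves. This includes the usual vacua, with or without five-branes: take G = SL_r and κ = 1, or G = E₈×E₈ in its adjoint representation and κ = 60.

**Theorem 3.** (a) Let X be a Calabi–Yau threefold with a rational polyhedral cone Π ⊂ Nef(X) such that Amp(X) ⊂ Aut(X)·Π. Then, up to automorphisms of X, the heterotic bundles form a bounded family. In particular only finitely many values of c₃(V) and hⁱ(X,V) occur.

(b) Consider a smooth projective family of Calabi–Yau threefolds over a base of finite type. If all fibres satisfy the Morrison–Kawamata cone conjecture, then the pairs (fibre, heterotic bundle) form a bounded family up to isomorphism.

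The cone conjecture says that the cone of effective nef classes has a rational polyhedral fundamental domain for Aut(X). It is open in general. It holds, so that Theorem 3 is unconditional, in the following cases:

* smooth anticanonical hypersurfaces in Fano fourfolds, such as the tetraquadric (Kollár, in [Bo]);
* the general Schoen threefold [GM];
* the smooth Weierstrass Calabi–Yau threefolds of [FMW] over a del Pezzo surface B, with Picard number ρ(B)+1. Their nef cone is spanned by π\*Nef(B) and σ − π\*K_B, where σ is the section.

**Theorem 4.** Let A be ample and D nef, both integral.

(a) Given r, c₁ and c₂, there is λ₀ such that stability and semistability for A + λD are independent of λ ≥ λ₀.

(b) Assume characteristic zero, and let D have numerical dimension d with 1 ≤ d < n. Let E have rank r and be stable for the curve class DᵈAⁿ⁻¹⁻ᵈ. Put
$$c=\max\bigl\{1,\ \Delta(E)\cdot D^{j}A^{n-2-j}/r\ \ (0\le j<d)\bigr\}.$$
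Then E is stable for A + λD whenever λ > 4dr³c·(A+D)ⁿ.

For D = π\*H, the proof of [FMW, Theorem 7.1] shows that their bundles with irreducible spectral cover satisfy the hypothesis of (b). So (b) answers their question in every rank and dimension.

The constant M in Theorem 1 is not effective. Rationality of Π is essential: §7 gives an irrational simplicial cone on which c₃ is unbounded while r, c₁ and c₂ stay fixed.

### Method

As in [GT, La2], we move the polarization to a wall and use induction on the rank. At a wall, Δ(E) is a positive combination of the discriminants of two smaller sheaves and a class −ξ². Near the boundary these three terms might be huge and cancel, since Bogomolov's inequality controls only one linear function of each.

We exclude cancellation using a property of sequences of discriminants, *positivity at infinity* (§5). For −ξ² it comes from an estimate on the degenerating Hodge metric (§3). It passes to all semistable sheaves by a path argument in an enlarged space of polarizations (§4).

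The estimate in §3 is an elementary analogue of the reduction theory for Hodge metrics in [BKT]. Its use is inspired by the finiteness theorems for Hodge classes and flux vacua in [CDK, BGST].

## 2. Quoted results

For a curve class α, call E *α-semistable* if ξ_F·α ≤ 0 for all proper F, and *α-stable* if these inequalities are strict. We use the following results, together with standard facts from [HL].

**(H) Hodge index.** If A is ample and x ∈ N¹(X)_ℝ satisfies x·Aⁿ⁻¹ = x²·Aⁿ⁻² = 0, then x = 0. If Ω is a product of n−2 nef classes, the form (x,y) ↦ xyΩ has at most one positive eigenvalue.

**(B) Bogomolov's inequality** [La1, Theorems 3.2, 3.3]. Let A be ample and integral, and let Ω be a product of n−2 nef integral classes. Every AΩ-semistable sheaf of rank r satisfies Δ·Ω ≥ −b. Here b depends only on X, A, Ω and r, and b = 0 in characteristic zero. (Langer assumes AΩ ≢ 0. Otherwise Ω is a pseudoeffective class of degree zero, hence numerically trivial [FL].)

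**(M) Boundedness** [Ma], [La1, Theorem 4.4]. Reflexive sheaves with fixed rank and numerical c₁, and with c₂·Aⁿ⁻² and μ_{A,max} bounded above, form a bounded family. So do torsion-free sheaves with fixed Hilbert polynomial and μ_{A,max} bounded above. Both statements hold in smooth projective families over a base of finite type.

**(L) Lorentzian polynomials** [BH, Definition 2.1, Theorem 2.16, Proposition 3.1, Theorem 4.6]. These are certain homogeneous polynomials with nonnegative coefficients. We need only four facts.

1. The class is closed under the derivatives ∂/∂t_i.
2. The Hessian of a nonzero member of degree ≥ 2 has exactly one positive eigenvalue at each point of the open positive orthant.
3. If the D_i are nef, then (Στ_iD_i)ⁿ is Lorentzian.
4. A Lorentzian polynomial of degree n stays Lorentzian when each power τ_iᵏ is replaced by $e_k(t_{i1},\dots,t_{in})/\binom nk$. Here e_k is the elementary symmetric polynomial.

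## 3. Degeneration of the Hessian metric

**Conventions on sequences.** Fix a nonprincipal ultrafilter on ℕ. We suppress the index of a sequence. Every assertion about sequences, including "constant" and "bounded", is meant for almost all indices. Thus:

* a bounded sequence of vectors has a limit;
* a sequence in a finite set is constant;
* an unbounded real sequence tends to +∞ or −∞.

Write a ≲ b if |a| ≤ Cb for some constant C. Write a ≪ b if |a| ≤ εb for every constant ε > 0. Write a ≈ b if a ≲ b ≲ a. Two positive sequences satisfy exactly one of a ≪ b, a ≈ b and b ≪ a.

Let W be a finite-dimensional real vector space with a rational structure.

**Definition.** A sequence g of positive semidefinite forms on W is *tame* if:

(T1) g(x,y) ≲ g(x,x) for all constant x, y ∈ W;

(T2) for every sequence θ ≥ 0, the subspace W_θ = {x ∈ W : g(x,x) ≲ θ} is rational.

Tameness is preserved by sums, by multiplication by nonnegative sequences, and by pullback along rational linear maps.

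**Lemma 5.** Let g be tame and positive definite. Then W has a constant rational basis (e_i) such that g(x,x) ≈ Σx_i²g(e_i,e_i) for every sequence x = Σx_ie_i.

*Proof.* The subspaces W_θ are totally ordered by inclusion, so they form a rational flag 0 = W⁰ ⊂ … ⊂ Wˡ = W. The smallest member containing x is W_{g(x,x)}. Hence there are θ₁ ≪ … ≪ θ_l such that g(x,x) ≈ θ_j for all constant x ∈ Wʲ∖Wʲ⁻¹.

Choose a rational basis adapted to the flag, and divide its vectors of level j by √θ_j. The resulting Gram matrix is bounded. By (T1), its entries between levels i < j are ≲ √(θ_i/θ_j), so they tend to zero. Each diagonal block has a positive definite limit, because every nonzero constant vector in that block has g(x,x) ≈ θ_j. So the whole matrix has a positive definite limit. ∎

**Proposition 6.** Let f ≠ 0 be Lorentzian of degree d ≥ 2, with rational coefficients. At a point t of the open positive orthant, put
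$$a(x)=\partial_x\log f,\qquad g(x,y)=-\partial_x\partial_y\log f .$$

(i) We have g(x,x) ≥ a(x)²/d. If g(x,x) = 0, then ∂_x f vanishes identically.

(ii) For every sequence of points t, the sequence g is tame.

*Proof.* Write f″ for the Hessian, so that g = a² − f″/f. Euler's identity gives f″(t,t) = d(d−1)f and f″(t,x) = (d−1)f·a(x). By (L), f″(x,x) ≤ f″(t,x)²/f″(t,t). This is the inequality in (i). We prove the rest by induction on d.

*The case d = 2.* Write f(t) = q(t,t), and divide by the rational subspace ker q. Then q is nondegenerate with one positive eigenvalue. Let u_i be the nonzero images of the coordinate vectors. They span the quotient and satisfy q(u_i,u_j) ≥ 0. Put H = Σt_iu_i. The form g is a positive multiple of
$$p(x,y)=\frac{2q(x,H)q(y,H)}{q(H,H)}-q(x,y),$$
which is positive definite. This proves (i).

Rescale so that max t_i = 1. If lim q(H,H) > 0, then p has a positive definite limit and is tame. Otherwise, choose u = u_i with lim t_i > 0. It is isotropic, and t_j → 0 whenever q(u,u_j) > 0. The remaining u_j lie in u^⊥ and have nonnegative square, so they are multiples of u. The multiples are positive because q(u,u_l) > 0 for some l.

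After rescaling again, we therefore have
$$H=u+\varepsilon Q,\qquad q(u,Q)=1,\qquad q(H,H)=2\varepsilon(1+O(\varepsilon)),$$
with Q bounded and 0 < ε ≪ 1. For constant x and y there are three cases.

* If x ∉ u^⊥, then p(x,x) ≈ 1/ε and p(x,y) ≲ 1/ε.
* If x ∈ u^⊥∖ℝu, then p(x,x) → −q(x,x) > 0 and p(x,y) ≲ 1.
* For x = u, we have p(u,u) ≈ ε and p(u,y) = (q(u,y)+O(ε))/(1+O(ε)) − q(u,y) ≲ ε.

These give (T1). They also give (T2), since ℝu and u^⊥ are rational.

*The case d ≥ 3.* We may discard variables that do not occur in f. Let f_i = ∂f/∂t_i, with associated forms a_i and g_i. Put
$$w_i=\frac{t_if_i}{d\,f},\qquad c=\frac{d-2}{d}.$$
Euler's identity gives
$$\sum w_i=1,\qquad \sum w_ia_i=\frac{d-1}{d}\,a,\qquad \sum w_i\frac{f_i''}{f_i}=c\,\frac{f''}{f}.$$
Expanding the squares yields
$$\tilde g:=\sum w_ig_i=c\,g+\sum w_i(a-a_i)^2. \tag{1}$$

Let G and G̃ be the matrices of g and g̃ in the coordinate basis (e_i). Since g(e_i,·) = (f_i/f)(a−a_i), identity (1) reads
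$$\tilde G=cG+GRG,\qquad R=\operatorname{diag}\bigl(w_i(f/f_i)^2\bigr).$$
The coefficients of f are nonnegative, so G_ii ≤ (f_i/f)². Thus R_iiG_ii ≤ w_i. The matrix K = RG is a product of positive semidefinite matrices and has trace at most 1. Hence its spectrum lies in [0,1], and GRG ≤ G. We obtain
$$c\,g\le\tilde g\le 2g. \tag{2}$$

If g(x,x) = 0, then all g_i(x,x) vanish. By induction ∂_x f_i ≡ 0 for all i, so ∂_x f ≡ 0. This proves (i). By induction g̃ is tame, so (2) gives (T2) for g.

For (T1), consider B = RG̃ = cK + K². By (T1) for g̃,
$$B_{ij}\lesssim R_{ii}\tilde G_{ii}\le 2.$$
So B is bounded, and its spectrum lies in [0,2]. The function ψ(z) = 2/(c+√(c²+4z)) is holomorphic near [0,2]. It satisfies ψ(cz+z²) = 1/(c+z) near [0,1]. Therefore
$$(c+K)^{-1}=\psi(B)=\frac1{2\pi i}\oint\psi(z)(z-B)^{-1}dz,$$
where the contour is fixed and surrounds [0,2]. On this contour the resolvent is bounded, by Cramer's rule. Hence (c+K)⁻¹ is bounded.

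Finally G = G̃(c+K)⁻¹. For constant x and y this gives
$$g(x,y)=\tilde g\bigl(x,(c+K)^{-1}y\bigr)\lesssim\tilde g(x,x)\le2g(x,x).\qquad∎$$

## 4. An enlarged space of polarizations

Take D₁, …, D_m as in Theorem 1, and put N = N¹(X)_ℝ. By (H), a class x ∈ N is determined by the numbers x·D_I with |I| = n−1. So N, its rational structure and its intersection form depend only on the intersection numbers of the D_i. All integral classes lie in the lattice {x : x·D_I ∈ ℤ for all I}.

Let Γ be the dual of Symⁿ⁻²N. We regard codimension two classes as elements of Γ. Put γ(E) = Δ(E)/r = c₁²/r − 2ch₂. For an exact sequence 0 → E′ → E → E″ → 0 of torsion-free sheaves of positive ranks r′, r, r″,
$$\gamma(E)=\gamma(E')+\gamma(E'')+\frac{1}{rr'r''}\,(-\xi_{E'}^2). \tag{3}$$

Let J = {1,…,m}×{1,…,n} and 𝒯 = (ℝ_{>0})ᴶ. If S ⊂ J has k_i elements in row i, put
$$P_S=\prod_i\frac{(n-k_i)!}{n!}\,D_i^{k_i},\qquad t^S=\prod_{j\in S}t_j .$$
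Define
$$h_k(t)=\sum_{|S|=k}t^SP_S,\qquad v=h_n,\quad \alpha=h_{n-1},\quad\Omega=h_{n-2}.$$
We view v(t) as a number and α(t) as a curve class. For t ∈ 𝒯 and k ≤ n, every monomial D_I of degree k occurs in h_k(t) with a positive coefficient.

If t_ij = τ_i for all j, then h_k(t) = Hᵏ/k! with H = Στ_iD_i. So 𝒯 contains all the polarizations of Theorem 1. Its advantage is that the h_k are *multi-affine*: they have degree at most one in each variable.

By (L), v is Lorentzian. The definition of P_S gives
$$\Bigl(\sum_j\frac{\partial}{\partial t_{ij}}\Bigr)h_k=D_i\,h_{k-1}\qquad(1\le k\le n). \tag{4}$$
Choose a rational linear section x ↦ (x_i) of the surjection ℝᵐ → N. Embed N in ℝᴶ by giving x the coordinate x_i throughout row i. By (4), the forms of Proposition 6 for f = v restrict to forms on N satisfying
$$\frac{x\cdot\alpha(t)}{v(t)}=a(x),\qquad \frac{xy\cdot\Omega(t)}{v(t)}=a(x)a(y)-g(x,y). \tag{5}$$
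The form g is positive definite on N. Indeed, g(x,x) = 0 implies that x·α(t) vanishes identically in t, and so x = 0.

**Lemma 7 (walls).** Let E be torsion-free.

(i) As t ranges over a compact subset of 𝒯, only finitely many classes ξ_F satisfy ξ_F·α(t) ≥ 0.

(ii) Let Z ⊂ 𝒯 be connected, and let E be α(t)-semistable for some t ∈ Z. Then one of the following holds:

* E is stable at every point of Z;
* there are t′ ∈ Z and an exact sequence 0 → E′ → E → E″ → 0, with E′ and E″ torsion-free, α(t′)-semistable and of smaller rank, such that ξ_{E′}·α(t′) = 0.

*Proof.* Embed E in a direct sum of copies of a line bundle. Taking determinants shows that each ξ_F·D_I is bounded above independently of F. The inequality ξ_F·α(t) ≥ 0 then bounds these integers below. This proves (i).

By (i), stability is open in t. Semistability is closed. So if E is not stable throughout Z, it is semistable but not stable at some t′ ∈ Z. Take for E′ a saturated proper subsheaf of the same slope. ∎

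**Lemma 8 (paths).** Let φ ≠ 0 be a homogeneous multi-affine polynomial of degree p on ℝᴶ. Let t ∈ 𝒯 satisfy φ(t) ≤ 0. Then there are a connected set Z ⊂ 𝒯 ∩ {φ ≤ 0} containing t, and a point t\* of the closed orthant, such that:

* t\* has exactly p nonzero coordinates, and φ(t\*) < 0;
* t\* + ε**1** ∈ Z for all small ε > 0, where **1** = (1,…,1).

*Proof.* Suppose first that φ(t) = 0. Choose a minimal S such that sˢ occurs in φ(t+s). Moving only the coordinates in S, with suitable signs, makes φ negative at once. So we may assume φ(t) < 0.

Let u be a point of the closed orthant with φ(u) < 0 and with l > p nonzero coordinates. Then
$$\sum_{j:\,u_j\neq0}\varphi(u|_{u_j=0})=(l-p)\,\varphi(u)<0 .$$
Some term on the left is negative. Since φ is affine in that coordinate, we can decrease the coordinate to zero while keeping φ < 0.

Repeating this gives a compact path in {φ < 0} from t to a point t\* with p nonzero coordinates. Let Z consist of t and the translates of this path by ε**1** for 0 < ε ≤ ε₀, with ε₀ small. ∎

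## 5. Positivity at infinity

A *lattice sequence* is a sequence of rational vectors with bounded denominators. Its *hull* is the smallest rational affine subspace containing almost all of its terms.

A rational affine function is bounded on a lattice sequence if and only if it is constant on the hull. Indeed, if it is bounded then it takes finitely many values, so it is constant on the sequence. In particular, the sequence is bounded if and only if its hull is a point.

**Definition.** Let t be a sequence in 𝒯. A lattice sequence γ in Γ is *t-positive* if it is bounded, or if
$$(\gamma-\gamma_0)\cdot\Omega(t)>0$$
for **every** constant rational point γ₀ of its hull.

**Lemma 9.** Let γ = Σc_jγ_j be a finite sum of t-positive sequences, with constant rational coefficients c_j > 0. Then γ is t-positive. If γ is bounded, so is every γ_j.

*Proof.* We may assume that some γ_j is unbounded. The hull of γ lies in Σc_j·hull(γ_j). So every rational point of it can be written γ₀ = Σc_jγ_{j,0}, with γ_{j,0} a rational point of hull(γ_j). Then
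$$(\gamma-\gamma_0)\cdot\Omega(t)=\sum c_j(\gamma_j-\gamma_{j,0})\cdot\Omega(t).$$
The bounded γ_j contribute zero, and the others contribute positively. Hence the left side is positive. In particular γ ≠ γ₀, so γ is unbounded. ∎

**Proposition 10.** Let ξ be an unbounded lattice sequence in N with ξ·α(t) = 0. Then −ξ² is unbounded and t-positive.

*Proof.* Write the hull of ξ as ξ₀ + T, with ξ₀ rational and T ≠ 0 a rational subspace. Put η = ξ − ξ₀. By Proposition 6, g is tame on N. Choose a basis (e_i) of T as in Lemma 5, and write
$$\eta=\sum x_ie_i,\qquad \delta_i=g(e_i,e_i),\qquad L=g(\eta,\eta)\approx\sum x_i^2\delta_i>0 .$$
Each x_i is a nonconstant rational affine function on the hull, so |x_i| → ∞. Therefore δ_i ≪ L and |x_i|δ_i ≪ L. By (T1), g(e_i,ξ₀) ≲ δ_i. It follows that g(η,ξ₀) ≪ L.

The hypothesis on ξ says that a(ξ₀) = −a(η). So (5) gives
$$\frac{(\xi_0^2-\xi^2)\cdot\Omega(t)}{v(t)}=L+a(\eta)^2+2g(\xi_0,\eta)\ \ge\ \frac L2 . \tag{6}$$
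Using a(x)² ≤ n·g(x,x), we also get
$$\frac{e_ie_j\cdot\Omega(t)}{v(t)}\lesssim\sqrt{\delta_i\delta_j}\ll L,$$
$$\frac{\xi_0e_i\cdot\Omega(t)}{v(t)}=-a(\eta)a(e_i)-g(\xi_0,e_i)\lesssim\sqrt{L\delta_i}+\delta_i\ll L .$$

Let U ⊂ Γ be the span of the classes e_ie_j and ξ₀e_i. The hull of −ξ² lies in −ξ₀² + U. For a constant point γ₀ of this affine space, the last two estimates give (γ₀+ξ₀²)·Ω(t)/v(t) ≪ L. Together with (6), this gives (−ξ² − γ₀)·Ω(t) > 0. Both assertions follow. ∎

In the next proposition and in the proof of Theorem 1, if the characteristic is zero, X may vary along the sequence provided the intersection numbers of the D_i stay fixed. This does not change N, Γ, v, α, Ω or the constant in (B).

**Proposition 11.** Let E be a sequence of α(t)-semistable sheaves of constant rank. Then γ(E) is t-positive.

*Proof.* We use induction on the rank, for all sequences t at once. Suppose γ = γ(E) is not t-positive. Then γ is unbounded, and there is a rational point γ₀ of its hull such that
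$$\varphi(s)=(\gamma-\gamma_0)\cdot\Omega(s)$$
satisfies φ(t) ≤ 0. The polynomial φ is nonzero because γ ≠ γ₀.

Apply Lemma 8 to each term of the sequence, obtaining Z and t\*. The support S of t\* is constant, has n−2 elements, and satisfies
$$(\gamma-\gamma_0)\cdot P_S<0. \tag{7}$$
One of the two alternatives of Lemma 7(ii) holds for almost all indices.

*Suppose E splits at a point t′ ∈ Z.* By induction, γ(E′) and γ(E″) are t′-positive. The sequence −ξ_{E′}² is t′-positive too: it is either bounded or covered by Proposition 10. By (3) and Lemma 9, γ is t′-positive. This contradicts φ(t′) ≤ 0.

*Suppose E is stable throughout Z,* as always happens in rank one. Since t\* has only n−2 nonzero coordinates, α(t\*) = 0. By (4),
$$\lim_{\varepsilon\to0}\varepsilon^{-1}\alpha(t^*+\varepsilon\mathbf 1)=A\cdot\Omega(t^*)=(t^*)^S\,A\cdot P_S .$$
This limit is taken for each index separately. It shows that E is AP_S-semistable. By (B), γ·P_S is bounded below. By (7) it is bounded above. So this linear function is constant on the hull of γ, which gives (γ−γ₀)·P_S = 0. This contradicts (7). ∎

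## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Let E be a sequence of α(t)-semistable sheaves of rank r, with all γ(E)·D_I bounded above. It suffices to show that the quantities in (a), (b) and (c) are bounded along every such sequence.

(a) Suppose γ = γ(E) is unbounded, and take a rational point γ₀ of its hull. By Proposition 11, (γ−γ₀)·Ω(t) > 0. So (γ−γ₀)·D_I > 0 for some constant I. Then γ·D_I is bounded on both sides, hence constant on the hull. This is a contradiction.

(c) Let F be proper with ξ_F·α(t) = 0. Its saturation E′ has the same first Chern class, because E is semistable and α(t) is positive on nonzero effective divisors. Both E′ and E″ = E/E′ are α(t)-semistable.

By Propositions 10 and 11, the three terms on the right of (3) are t-positive. Their sum is bounded by (a). Lemma 9 shows that γ(E′), γ(E″) and ξ_F² are all bounded. By Proposition 10, ξ_F is bounded.

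(b) We use induction on r. If E is A-semistable, there is nothing to prove. Otherwise apply Lemma 7(ii) with Z = 𝒯, noting that α(**1**) is a positive multiple of Aⁿ⁻¹. We obtain t′, E′ and E″.

The proof of (c), applied at t′, bounds γ(E′), γ(E″) and ξ_{E′}. By induction, μ_{A,max} − μ_A is bounded for E′ and E″. The bound on ξ_{E′} bounds μ_A(E′) − μ_A(E) and μ_A(E″) − μ_A(E). The claim follows from
$$\mu_{A,\max}(E)\le\max\{\mu_{A,\max}(E'),\mu_{A,\max}(E'')\}.\qquad∎$$

**Enlarging a cone.** Let Π ⊂ Nef(X) be rational polyhedral. For each subset of its generators whose sum is ample, adjoin finitely many integral ample classes spanning a cone with that sum in its interior.

If H ∈ Π is ample, the sum of the generators that occur in H is ample. Also, H minus a small multiple of that sum lies in Π. So all of Π ∩ Amp(X) lies in the interior of the enlarged cone, where Theorem 1 applies. The same reasoning shows that Π ∩ Amp(X) is a union of relatively open faces, hence semialgebraic.

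**Proof of Theorem 2.** Part (a) follows from Theorem 1(b) and (M).

For (b), let Ξ be the finite set of integral classes allowed by Theorem 1(c). Partition Π ∩ Amp(X) according to the signs of the polynomials ξ·Hⁿ⁻¹ for ξ ∈ Ξ, and then into connected components. There are finitely many pieces.

Let Z be a piece, and let E be semistable at H ∈ Z. By Lemma 7(i), for H′ near H, every proper F with ξ_F·H′ⁿ⁻¹ ≥ 0 has ξ_F·Hⁿ⁻¹ = 0. Such a class ξ_F lies in Ξ, so its polynomial vanishes on all of Z. Thus semistability of E is open in Z. It is also closed, so it holds throughout Z. The proper subsheaves of the same slope are the same at all points of Z, so stability is constant too.

Gieseker stability and semistability of a slope semistable sheaf are tested on its saturated proper subsheaves F of the same slope. With ch(E) fixed, the sheaves E are bounded by (a), and ξ_F ∈ Ξ. By Grothendieck's lemma [HL, Lemma 1.7.9], these F form a bounded family. Hence they have finitely many numerical Chern characters. Refine the partition by the signs of the coefficients of
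$$k\longmapsto\int_X\Bigl(\frac{\operatorname{ch}F}{\operatorname{rk}F}-\frac{\operatorname{ch}E}{r}\Bigr)e^{kH}\operatorname{td}(X).$$
These coefficients are finitely many polynomials in H. ∎

## 7. Heterotic bundles

**Proof of Theorem 3.** We first reduce to bounding the vector bundles V. A G-structure on V is a section of the associated bundle with fibre GL_r/G. Since G is reductive, GL_r/G is a closed orbit in a representation of GL_r. So a G-structure is a section of an associated vector bundle that satisfies a closed condition. Over a bounded family of bundles V, such sections are parametrized by a scheme of finite type.

(a) Enlarge Π as in §6, and call the generators D_i. Automorphisms preserve the heterotic condition, so we may assume V is semistable for an ample class in Π. We have c₁(V) = 0 and
$$\Delta(V)\cdot D_i\le 2r\kappa\,c_2(X)\cdot D_i. \tag{8}$$
Theorem 1(b) and (M) give boundedness.

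(b) By Noetherian induction, it suffices to treat an integral base after some dominant base change of finite type. Let Y be the geometric generic fibre. It is isomorphic to a very general closed fibre, over an isomorphism of ground fields. So it satisfies the cone conjecture.

Let Π be a fundamental domain for Y. Its generators are effective and nef, hence semiample by log abundance for threefolds [KMM]. The image of Aut(Y) in GL(N¹(Y)) is finitely generated, by Looijenga's theorem on groups with a rational polyhedral fundamental domain [Lo]. Enlarge Π as in §6, with semiample generators D_i.

After a dominant base change, the D_i extend to relatively semiample line bundles. We may also assume that finitely many automorphisms generating the above image extend to the family.

Since h^{2,0} = 0, specialization identifies N¹(Y)_ℝ with N¹(X_u)_ℝ for every fibre X_u. Ampleness is an open condition in families, so Amp(X_u) ⊂ Amp(Y). Thus an automorphism of X_u moves any given Kähler class into the interior of the cone spanned by the nef classes D_i|X_u.

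The intersection numbers of these classes and the right side of (8) do not depend on u. So Theorem 1(b) holds with one constant for all u. The relative form of (M) completes the proof. ∎

Elliptic Calabi–Yau threefolds form a bounded family [FHS]. The cone conjecture would therefore give finiteness of heterotic bundles on all of them at once.

**Example: rationality is necessary.** Let C be an elliptic curve. On C×C, let F₁ and F₂ be the fibre classes and δ the diagonal. Put e = F₁+F₂ and f = δ − 2F₂. Then e² = 2, f² = −4 and e·f = 0. For positive integers x, y with x² − 2y² = 1, put
$$e'=xe+yf,\qquad f'=2ye+xf .$$
These classes have the same intersection numbers as e and f, and xe′ − yf′ = e.

On X = C³, let z be the class of C×C×{point}. Take line bundles L and L′ of classes e′ − xz and 3f′ + yz. Put
$$V=L\oplus L\oplus L^{-2}\oplus L'\oplus L'^{-1}.$$
Then
$$c_1(V)=0,\qquad c_2(V)=-3L^2-L'^2=15e^2+6ez,\qquad c_3(V)=-2L^3=12x .$$
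The class h = 6xe′ + yf′ is ample on C×C, since h² = 72x² − 4y² > 0 and h·e > 0. For H = h + (h²/24)z one finds L·H² = L′·H² = 0. So V is H-polystable.

All these H lie in the cone spanned by the three nef classes √2e ± f and z. The rank, c₁ and c₂ are fixed, while c₃ is unbounded.

## 8. The question of Friedman, Morgan and Witten

**Proof of Theorem 4.** Part (a) is Theorem 2(b) for the cone spanned by A and D.

For (b) we replace the factors D by A one at a time, as in Langer's change-of-polarization arguments [La1]. Put
$$\beta_j=D^{d-j}A^{n-1-d+j}\quad(0\le j\le d),\qquad w=(A+D)^n .$$
We may assume r ≥ 2. Let u_j be the supremum of ξ_F·β_j/r over proper F. Stability and integrality give u₀ ≤ −1/r. We claim that
$$u_j\le U_j:=rc\,(2rw)^j\qquad(1\le j\le d). \tag{9}$$

Fix 0 ≤ j < d and put Ω = Dᵈ⁻¹⁻ʲAⁿ⁻¹⁻ᵈ⁺ʲ. Then β_j = DΩ and β_{j+1} = AΩ. If E is β_{j+1}-semistable, then u_{j+1} ≤ 0.

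Otherwise let E₁, …, E_l be its Harder–Narasimhan factors for β_{j+1}, of ranks r_i. Put
$$y_i=\frac{c_1(E_i)}{r_i}-\frac{c_1(E)}r,\qquad a_i=y_iA\Omega,\qquad b_i=y_iD\Omega,\qquad s=a_1-a_l>0 .$$
We have γ(E) = Σγ(E_i) − Σr_iy_i². So (B) gives −Σr_iy_i²Ω ≤ c.

Let P = A²Ω, Q = ADΩ and R = D²Ω. Then P > 0 and 1 ≤ Q ≤ w. Also R = 0 for j = 0, and R ≥ 1 for j > 0. By (H), Q² ≥ PR, and the Gram determinant of A, D, y_i is nonnegative. The latter means
$$Ra_i^2-2Qa_ib_i+Pb_i^2\le(Q^2-PR)(-y_i^2\Omega).$$

The partial sums Σ_{k≤i} r_kb_k are at most u_j for i < l, and the full sum is zero. Summation by parts gives Σr_ia_ib_i ≤ su_j. Also Σr_ia_i² ≥ s²/2. Summing the last display with weights r_i therefore gives
$$Rs^2/2-2Qu_js\le Q^2c .$$
Since Σr_ia_i = 0, the Harder–Narasimhan polygon gives
$$u_{j+1}\le\sum_{a_i>0}r_ia_i\le rs/4 .$$

For j = 0 we get s ≤ rQc/2, so u₁ ≤ U₁. For j > 0, induction gives s ≤ 4QU_j + Q√(2c) ≤ 8wU_j, so u_{j+1} ≤ U_{j+1}. This proves (9).

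The curve classes DᵏAⁿ⁻¹⁻ᵏ are numerically trivial for k > d. Moreover $\binom{n-1}{d-j}\le\binom{n-1}{d}\binom dj$. Hence, for every proper F,
$$\frac{\xi_F\cdot(A+\lambda D)^{n-1}}{r}\le\binom{n-1}{d}\lambda^d\Bigl[-\frac1r+rc\Bigl(\bigl(1+\tfrac{2rw}{\lambda}\bigr)^d-1\Bigr)\Bigr].$$
We have (1+x)ᵈ − 1 ≤ 2dx when 0 ≤ dx ≤ 1. So the bracket is negative for λ > 4dr³cw. ∎
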